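\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Szpiro's inequality for $K3$ surfaces]
{The number of triple points in a family of $K3$ surfaces,
Szpiro's inequality and modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $C$ be a smooth projective curve over $\C$. By a $K3$ fibration we mean a morphism $f:X\to C$ from a smooth projective threefold whose general fibre is a $K3$ surface. Let $\rho$ and $T$ be the Picard number and the transcendental lattice of a very general fibre, and let $\T\subset R^2f_*\Z$ be the variation of Hodge structure (VHS) with fibre $T$. We write $S\subset C$ for the set of points with local monodromy of infinite order. We call $f$ \emph{unipotent} if all local monodromies of $\T$ are unipotent. Semi-stable families are unipotent.

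For a non-constant semi-stable elliptic surface $g:E\to C$, with fibres of type $I_{n_s}$ over $S$, one has
\begin{equation}\label{ell}
\sum_{s\in S}n_s=12\deg g_*\omega_{E/C}\le 6\deg\Omega^1_C(\log S).
\end{equation}
The equality is Noether's formula, the inequality is Arakelov's, and their combination is Szpiro's inequality \cite{Sz}. The second half of (\ref{ell}) is known for $K3$ surfaces. Jost and Zuo \cite{JZ} proved that a non-isotrivial unipotent family satisfies
\begin{equation}\label{ar}
\deg f_*\omega_{X/C}\le\deg\Omega^1_C(\log S),
\end{equation}
and the right side can be halved if the iterated Kodaira--Spencer map vanishes (see \cite[Lemmas 1.1, 1.2]{STZ}, whose proofs use only the VHS). Sun, Tan and Zuo \cite{STZ} showed that the families with $S\neq\emptyset$ which reach these bounds are modular.

Inequality (\ref{ar}) says nothing about the size of the singular fibres. In this paper we supply the analogue of the first half of (\ref{ell}), with the optimal constant. The constant does not depend on the degree of a polarization.

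After a local base change of some degree $\nu$, the fibre over $s\in C$ can be replaced by a \emph{Kulikov fibre}, that is, a reduced simple normal crossing fibre near which the canonical bundle is trivial \cite{Ku,PP}. It is smooth (type I), or a chain of surfaces with $m$ double curves (type II), or its dual complex is a sphere and it has $t$ triple points (type III). Put
$$
\delta_s=0\quad\text{(type I)},\qquad
\delta_s=\frac m\nu\quad\text{(type II)},\qquad
\delta_s=\frac{\sqrt{2t}}\nu\quad\text{(type III)}.
$$
This number depends only on the local monodromy, and is positive exactly for $s\in S$. The square root is forced on us, because a further base change of degree $\nu'$ multiplies $t$ by $\nu'^2$.

\begin{theorem}\label{A}
Every $K3$ fibration $f:X\to C$ satisfies
\begin{equation}\label{main}
\sum_{s\in S}\delta_s\le 12\deg f_*\omega_{X/C}.
\end{equation}
In particular, its Kulikov fibres have altogether at most $72\,(\deg f_*\omega_{X/C})^2$ triple points.

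Suppose that $f$ is unipotent, that $S\ne\emptyset$, and that (\ref{main}) is an equality. Then, after a finite base change \'etale over $C\setminus S$, there are semi-stable elliptic surfaces $g:E\to C$, $g':E'\to C$ and an isometric embedding of integral VHS
$$\T\subset R^1g_*\Z\otimes R^1g'_*\Z .$$
Thus $\rho\ge18$. Moreover, the fibres of $g$ and $g'$ have the same type wherever both are singular.
\end{theorem}

Proposition \ref{split} gives the exact condition for equality. Together with (\ref{ar}) we obtain Szpiro's inequality for $K3$ surfaces, and we can determine all the extremal families. Let $U$ denote the hyperbolic plane and $\sH$ the upper half plane. The period domains of $U\oplus\langle2\rangle$ and of $U^2$ are $\sH$ and $\sH\times\sH$.

\begin{theorem}\label{B}
Let $f$ be unipotent, with $S\neq\emptyset$.

{\bf a)} One has
$$\sum_{s\in S}\delta_s\le12\deg\Omega^1_C(\log S).$$
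Equality holds if and only if $T\cong U\oplus\langle2\rangle$ and the period map is an isomorphism from the universal cover of $C\setminus S$ onto $\sH$.

{\bf b)} If the iterated Kodaira--Spencer map is zero, then
$$\sum_{s\in S}\delta_s\le6\deg\Omega^1_C(\log S).$$
Equality holds if and only if $T\cong U^2$ and the period map is an isomorphism onto a fibre of one of the projections $\sH\times\sH\to\sH$.

In both cases of equality, $C\setminus S\cong\sH/\Gamma$ with $\Gamma\subset PSL_2(\Z)$ of finite index.
\end{theorem}

\begin{remark}
i) The extremal families of Theorem \ref{B} exist. They are the Inose surfaces of $E\times E$ and of $E\times E_0$, where $E$ is a modular family of elliptic curves and $E_0$ is constant (Remark \ref{inose}).

ii) We use the quasi-pullbacks of Borcherds' form of weight $12$ on $II_{2,26}$ \cite{Bo}. They were first applied to families of $K3$ surfaces by Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS}. Jorgenson and Todorov \cite{JT} proposed using automorphic forms to bound the number of singular fibres of polarized families. That a quasi-pullback vanishes at the cusps in the presence of roots goes back to Kond\=o \cite{Kn} and to Gritsenko, Hulek and Sankaran \cite{GHS}, and we differentiate the Fourier series as they do. The new points are a lower bound for the order of vanishing in terms of $\delta_s$, and a choice of embedding for which this order beats the weight for every lattice $T$ not contained in $U^2$.

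iii) For principally polarized abelian varieties, the closest results are Shepherd-Barron's determination of the nef cone of the perfect cone compactification \cite{SB} and the lower bound for the height by de Jong and Shokrieh \cite{dJS}. For curves of higher genus see \cite{Be}.
\end{remark}

\begin{corollary}\label{Cor}
Let $f:X\to C$ be a $K3$ fibration.

{\bf i)} If every reducible fibre is a Kulikov fibre, then the Picard number of $X$ is at most $36\,(\deg f_*\omega_{X/C})^2+21$.

{\bf ii)} If $C=\P^1$ and the fibres are anticanonical divisors, then a Kulikov fibre has at most $72$ triple points and at most $38$ components. These bounds are attained.

{\bf iii)} If $X$ is a Calabi--Yau $3$-fold and $f$ is semi-stable, then $f$ has at most $24$ singular fibres, with at most $288$ triple points in all.
\end{corollary}

\begin{remark}
i) Compactified Landau--Ginzburg models of Fano $3$-folds $Y$ are fibrations as in ii). For the standard models, the fibre at infinity has $(-K_Y)^3$ triple points \cite{Pz,CP}. So ii) is the mirror image of the Fano--Iskovskikh bound $(-K_Y)^3\le72$ for canonical Gorenstein Fano $3$-folds, which Prokhorov proved by the minimal model program \cite{Pr}. Our proof assumes no mirror, and applies to any base curve and any degree.

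ii) Sun, Tan and Zuo asked whether every rigid Calabi--Yau $3$-fold fibred by semi-stable $K3$ surfaces arises from their modular construction \cite[Remark 0.5]{STZ}, which gives four singular fibres and $\rho=19$. As a question about the fibration, this has a negative answer. Section 5 contains an example with five singular fibres and $\rho=18$.

iii) We do not know whether an analogue of (\ref{main}) holds for Calabi--Yau fibres of higher dimension, with a constant depending only on the dimension.
\end{remark}

\section{Local monodromy and periods}

In Sections 1--4, $f$ is unipotent and $S\ne\emptyset$. Then $\T$ extends to a VHS on $C\setminus S$ with non-constant period map, and $T$ is an even lattice of signature $(2,n)$, where $1\le n=20-\rho\le19$. The sheaf $\sL=f_*\omega_{X/C}$ is the canonical extension of the $(2,0)$-part of $\T$ \cite[Theorem 2.6]{Ko}. At a very general point, no non-zero vector of $T_\Q$ is orthogonal to the period.

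Embeddings of lattices are isometric, but \emph{need not be primitive}. If $T\subset M$ is an embedding, the elements of $O(T)$ of determinant $1$ whose extension by the identity of $T^\perp$ preserves $M$ form a subgroup of finite index. We may arrange that the monodromy lies in such a subgroup by a finite base change which is \'etale over $C\setminus S$. This multiplies $\sum\delta_s$, $\deg\sL$ and $\deg\Omega^1_C(\log S)$ by its degree, so we shall make such base changes freely.

For vectors $a,b$, let $a\wedge b$ be the operator $x\mapsto(x,a)b-(x,b)a$. Fix $s\in S$, and let $N$ be the logarithm of the local monodromy of $\T$. In type II, $I=\im N$ is an isotropic plane in $T_\Q$. In type III, $I=\im N^2$ is an isotropic line. Given a lattice $M\supset T$, we write
\begin{equation}\label{N}
N=e\wedge\lambda,\qquad\lambda\in T_\Q,\quad(e,\lambda)=0,
\end{equation}
and define $\delta_s(M)$ as follows.
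\begin{itemize}
\item In type II, $e,e'$ is a basis of $I\cap M$ and $\lambda=\delta_s(M)\,e'$ with $\delta_s(M)>0$.
\item In type III, $e$ generates $I\cap M$ and $\delta_s(M)=\sqrt{2(\lambda,\lambda)}$.
\end{itemize}
Here we use the Picard--Lefschetz formula of Friedman and Scattone (\cite{FS}; see \cite[Section 3.3]{AE} for both types). It says that for a Kulikov fibre $N$ has the form (\ref{N}) with $M=H^2(X_c,\Z)$, where $X_c$ is a nearby fibre. It also says that $\lambda=me'$ in type II and that $(\lambda,\lambda)=t$ in type III. Since $T$ is primitive in $H^2(X_c,\Z)$ and a base change of degree $\nu$ multiplies $N$ by $\nu$, we get $\delta_s=\delta_s(T)$.

\begin{lemma}\label{index}
$\delta_s(M)=[I\cap M:I\cap T]\cdot\delta_s$. In particular $\delta_s(M)\ge\delta_s$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the index. In type II, passing from $T$ to $M$ divides $e\wedge e'$ by $\kappa$. In type III it divides $e$ by $\kappa$, and hence multiplies $\lambda$ by $\kappa$.
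\end{proof}

Let $q=e^{2\pi iu}$ be a coordinate at $s$.

\begin{lemma}\label{orbit}
The period $\omega(u)\in T_\C$, normalized by $(\omega(u),e)=1$, generates $\sL$ at $s$. There is a holomorphic $\omega_0(q)$ near $q=0$ such that
$$\omega(u)=\exp(uN)\,\omega_0(q)\equiv\omega_0(q)+u\lambda\pmod{\C e}.$$
If $\im u_0$ is large and $|q|$ is small, then $\exp(u_0N)\,\omega_0(q)$ lies in the period domain.
\end{lemma}

\begin{proof}
By the nilpotent orbit theorem \cite{Sch}, a generator of $\sL$ has the form $\exp(uN)\omega_0(q)$, and $\exp(u_0N)\omega_0(0)$ is in the period domain. The last assertion follows by continuity. The real vectors orthogonal to a point of the period domain form a negative definite space, which cannot contain $e$. As $Ne=0$, this gives $(\omega_0(0),e)\ne0$, and we may divide by the unit $(\omega_0(q),e)$. Finally $N\omega_0\equiv\lambda$ and $N^2\omega_0\equiv0$ modulo $\C e$.
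\end{proof}

\section{Families of split type}

We call $T$ \emph{split} if it embeds in $U^2$. Let $H$, $H'$ be copies of $\Z^2$ with symplectic bases $a,b$ and $a',b'$. We identify $U^2$ with $H\otimes H'$, equipped with the form
$$(x\otimes x',y\otimes y')=-\langle x,y\rangle\langle x',y'\rangle .$$
If $T$ is split, we can choose the embedding so that the period is
$$(\tau a+b)\otimes(\tau'a'+b'),\qquad(\tau,\tau')\in\sH\times\sH .$$
The group $\Gamma(3)\times\Gamma(3)$ embeds in $O(U^2)$ with finite index. After a base change it contains the monodromy group, and $\tau,\tau'$ define morphisms $C\to X(3)$. Let $g:E\to C$ and $g':E'\to C$ be the resulting semi-stable elliptic surfaces. One of them may be constant. They are smooth over $C\setminus S$, and $\T\subset R^1g_*\Z\otimes R^1g'_*\Z$. Let $I_{n_s}$ and $I_{n'_s}$ be their fibres over $s\in S$.

\begin{proposition}\label{split}
If $T$ is split, then (\ref{main}) holds. It is an equality if and only if for every $s\in S$
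\begin{enumerate}
\item[(a)] $I\cap T=I\cap U^2$, and
\item[(b)] $n_s=n'_s$ or $n_sn'_s=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\sL\cong g_*\omega_{E/C}\otimes g'_*\omega_{E'/C}$, so Noether's formula gives
$$12\deg\sL=\sum_{s\in S}(n_s+n_s').$$
In suitable bases the local monodromy is $(\tau,\tau')\mapsto(\tau+n_s,\tau'+n'_s)$. Hence $N=e\wedge\lambda$ with
$$e=a\otimes a',\qquad\pm\lambda=n_s\,a\otimes b'+n'_s\,b\otimes a',\qquad(\lambda,\lambda)=2n_sn'_s .$$
If $n_sn'_s=0$, then $\delta_s(U^2)=n_s+n'_s$. Otherwise $\delta_s(U^2)=2\sqrt{n_sn'_s}\le n_s+n'_s$. Now apply Lemma \ref{index}.
\end{proof}

\section{Embeddings into $II_{2,26}$}

\begin{lemma}\label{embed}
Let $M$ be a non-degenerate even lattice and $M'$ an indefinite even unimodular lattice. If $M_\Q$ embeds in $M'_\Q$, then $M$ embeds in $M'$. This is the case if $M_\R$ embeds in $M'_\R$ with codimension at least $3$.
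\end{lemma}

\begin{proof}
The lattice $M$ is contained in a maximal even lattice of $M'_\Q$. All of these lie in one genus \cite[91:2]{OM}. This genus contains $M'$, and so consists of a single class. The second assertion follows from the local representation theorem and the Hasse--Minkowski theorem \cite[63:21, 66:3]{OM}.
\end{proof}

Let $\Lambda=II_{2,26}$. For an embedding $T\subset\Lambda$, let $R$ be the set of vectors of square $-2$ in the negative definite lattice $T^\perp$. It is a simply laced root system for the form $\langle\ ,\ \rangle=-(\ ,\ )$. Let $w$ be half the sum of a set $R^+$ of positive roots, let $h$ be the largest Coxeter number of a component of $R$, and put
$$k=12+\#R^+ .$$

\begin{proposition}\label{good}
If $T$ is not split, there is an embedding $T\subset\Lambda$ with $R\ne\emptyset$ and
$$\frac k{12}<\min\Big(h,\frac{|w|}{\sqrt2}\Big).$$
\end{proposition}

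\begin{proof}
As $S\ne\emptyset$, the space $T_\Q$ is isotropic. If $n=1$, then $T_\Q\cong U_\Q\oplus\langle c\rangle$ embeds in $U^2_\Q$, and $T$ is split by Lemma \ref{embed}. So $n\ge2$, and $R$ has rank at most $26-n\le24$.

List the Coxeter number of each component of $R$ as many times as the rank of that component, and add zeros to get numbers $x_1,\dots,x_{24}$. Put
$$\mu=\frac1{24}\sum x_i,\qquad V=\sum(x_i-\mu)^2 .$$
A component of rank $r$ and Coxeter number $x$ has $rx/2$ positive roots, and its Weyl vector has square length $rx(x+1)/12$. Therefore $k=12(\mu+1)$ and
$$72|w|^2-k^2=6(V+24\mu^2)+144\mu-144(\mu+1)^2=6\big(V-24(\mu+1)\big).$$
Also $V=\sum x_i^2-24\mu^2\le24\mu(h-\mu)$. Hence the single inequality
\begin{equation}\label{var}
V>24(\mu+1)
\end{equation}
implies both $k^2<72|w|^2$ and $h>\mu+1=k/12$. We arrange (\ref{var}) in three cases.

{\it Case 1: $9\le n\le19$.} Lemma \ref{embed} embeds $T\oplus D_4(-1)$ in $\Lambda$. Then $R$ has rank at most $17$, and it has a component of type $D$ or $E$. So at least seven of the $x_i$ are $0$, and at least four are $\ge6$. If $\mu\ge6$, then $V\ge7\mu^2>24(\mu+1)$. If $\mu\le6$, then
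$$V-24(\mu+1)\ge7\mu^2+4(6-\mu)^2-24(\mu+1)=11\mu^2-72\mu+120 .$$
This is positive, since the discriminant is $-96$.

{\it Case 2: $3\le n\le8$.} Embed $T$ in the first summand of $\Lambda=II_{2,18}\oplus E_8(-1)$. Eight of the $x_i$ equal $30$, and at least one is $0$. Thus
$$V-24(\mu+1)\ge\mu^2+8(30-\mu)^2-24(\mu+1)=9(\mu-28)^2+120>0 .$$

{\it Case 3: $n=2$.} Embed $T$ in the first summand of $\Lambda=II_{2,10}\oplus E_8(-1)^2$. The orthogonal complement of $T$ in $II_{2,10}$ has rank $8$. Its root system is not $E_8$, for otherwise $T$ would lie in $E_8(-1)^\perp\cong U^2$. Every other irreducible simply laced root system of rank $\le8$ has Coxeter number $\le18$. So sixteen of the $x_i$ equal $30$ and the other eight are $\le18$. Hence $20\le\mu\le26$ and
$$V\ge16(30-\mu)^2+8(\mu-18)^2\ge768>24\cdot27\ge24(\mu+1).\qedhere$$
\end{proof}

\section{Vanishing of the quasi-pullback at the singular fibres}

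Let $\sD$ be a connected component of the cone
$$\{\omega\in\Lambda_\C:\ (\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.$$
A root is a vector of square $-2$. Every primitive isotropic $e\in\Lambda$ belongs to a splitting $\Lambda=(\Z e+\Z e^*)\oplus L$ with $e^*$ isotropic, $(e,e^*)=1$ and $L\cong II_{1,25}$. The points of $\sD$ with $(\omega,e)=1$ are
$$\omega_z=e^*+z-\tfrac12(z,z)e,\qquad z\in L_\R+i\mathcal C,$$
where $\mathcal C$ is one component of the positive cone of $L_\R$.

\begin{theorem}[Borcherds {\cite[Section 10, Example 2]{Bo}}]\label{Phi}
There is a holomorphic function $\Phi$ on $\sD$, homogeneous of degree $-12$ and invariant under the isometries of $\Lambda$ of determinant $1$ which preserve $\sD$. Its divisor is the reduced union of the hyperplanes orthogonal to the roots. In every splitting as above one has, up to sign,
$$\Phi(\omega_z)=\sum_{\sigma\in W}\det(\sigma)\,\Delta\big((\sigma v_0,z)\big).$$
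Here $\Delta$ is Ramanujan's cusp form, $W$ is the reflection group of $L$, and $v_0\in L\cap\overline{\mathcal C}$ is the isotropic Weyl vector of $L$.
\end{theorem}

The Weyl vector has the same non-zero product with all simple roots. So every exponent $v$ in the Fourier series $\Phi(\omega_z)=\sum c(v)e^{2\pi i(v,z)}$ satisfies
\begin{equation}\label{exp}
v\in L\cap\overline{\mathcal C},\qquad(v,v)=0,\qquad(v,r)\ne0\ \text{ for every root }r\in L .
\end{equation}
We use nothing else about the coefficients.

\begin{lemma}\label{lower}
Let $R\subset L$ be a non-empty finite root system spanning a negative definite subspace, with $w$ and $h$ as in Section 3. Let $v$ satisfy (\ref{exp}).

{\rm i)} If $\lambda\in\mathcal C$ is orthogonal to $R$, then $(v,\lambda)\ge|w|\sqrt{(\lambda,\lambda)}$.

{\rm ii)} If $e'\in L\cap\overline{\mathcal C}$ is non-zero, isotropic and orthogonal to $R$, then $(v,e')\ge h$.
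\end{lemma}

\begin{proof}
Write $v=v_1+v_2$ with $v_2$ in the real span of $R$ and $v_1\perp R$. For $r\in R$, the number $\langle v_2,r\rangle=-(v,r)$ is a non-zero integer.

i) The length of $w$ does not depend on the choice of $R^+$, so we may take $R^+$ to consist of the roots which are positive on $v_2$. Then $v_2-w$ is dominant. Hence $\langle v_2-w,w\rangle\ge0$ and $|v_2|\ge|w|$. Since $v$ is isotropic, $(v_1,v_1)=|v_2|^2$. Now $(v,\lambda)=(v_1,\lambda)$ is non-negative, and the reversed Cauchy--Schwarz inequality in $L_\R$ gives
$$(v_1,\lambda)^2\ge(v_1,v_1)(\lambda,\lambda)\ge|w|^2(\lambda,\lambda).$$

ii) Let $p=(v,e')$, a non-negative integer. If $p=0$, then $v$ is proportional to $e'$ and so orthogonal to $R$, which is excluded. For $r\in R$ and $j\in\Z$, the vector $r+je'$ is a root of $L$. Thus (\ref{exp}) shows that $\langle v_2,r\rangle\in\Z\setminus p\Z$ for all $r\in R$.

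This property of $v_2$ is preserved by the Weyl group of $R$ and by translations by $p\,\Z R$. Using these, move $v_2$ to a point $x$ of the fundamental alcove dilated by $p$. Then $\langle x,\alpha\rangle\ge1$ for each simple root $\alpha$, and $\langle x,\theta\rangle\le p-1$ for the highest root $\theta$ of each component. One of these highest roots has height $h-1$. Hence $h\le p$.
\end{proof}

\begin{proposition}\label{order}
Let $T\subset\Lambda$ be an embedding with $R\ne\emptyset$. Then
$$h\sum_{s\text{ of type II}}\delta_s+\frac{|w|}{\sqrt2}\sum_{s\text{ of type III}}\delta_s\ \le\ k\deg\sL .$$
\end{proposition}

\begin{proof}
Choose $\sD$ to contain the periods. After a base change, the monodromy acts on $\Lambda$ with determinant $1$ and fixes $T^\perp$ pointwise. The function
$$\Psi(\omega)=\Phi(\omega)\Big/\prod_{r\in R^+}(\omega,r)$$
is holomorphic on $\sD$, homogeneous of degree $-k$, and invariant under the monodromy. So $\psi=\Psi(\omega)\,\omega^{\otimes k}$, with $\omega$ the period, is a holomorphic section of $\sL^k$ over $C\setminus S$.

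This section is not zero. Indeed, if a root of $\Lambda$ is orthogonal to a very general period, then so is its projection to $T_\Q$. That projection must vanish, so the root lies in $R$. The zeros of $\Phi$ belonging to $R$ are simple and have been divided out.

Fix $s\in S$. Write $N=e\wedge\lambda$ as in (\ref{N}) for $M=\Lambda$, and split $\Lambda$ at $e$. We may change $\lambda$, and $e'$ in type II, by multiples of $e$ so that they lie in $L_\Q$ and $L$ respectively. Each $r\in R$ is orthogonal to $e$, so $r=\bar r+c_re$ with $\bar r\in L$ and $c_r\in\Z$. The vectors $\bar r$ form a copy of $R$ in $L$ which is orthogonal to $\lambda$, and
$$(\omega_z,r)=(z,\bar r)+c_r .$$

Let $D=\prod_{r\in R^+}\partial_{\bar r}$, a product of directional derivatives. The constant $c=D\prod_{r\in R^+}(z,\bar r)$ is non-zero, because $P(\partial)P>0$ for every non-zero real homogeneous polynomial $P$ on a Euclidean space. If $\omega_z\in T_\C$, all the factors $(\omega_z,r)$ vanish, and the Leibniz rule gives
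\begin{equation}\label{series}
\Psi(\omega_z)=c^{-1}D\Phi(\omega_z)=\sum_vb(v)e^{2\pi i(v,z)}.
\end{equation}
The exponents satisfy (\ref{exp}). The series is the Fourier series of $c^{-1}D\Phi$, so it converges absolutely and locally uniformly on all of $L_\R+i\mathcal C$.

By Lemma \ref{orbit}, a generator of $\sL$ at $s$ is $\omega_{z(u)}$ with
$$z(u)=z_1(q)+(u-u_0)\lambda,$$
where $z_1(q)$ stays in a compact subset of $L_\R+i\mathcal C$ for small $|q|$. Letting $\im u\to\infty$, we see that $\lambda\in\overline{\mathcal C}$. Put $\beta=h\,\delta_s(\Lambda)$ in type II and $\beta=|w|\,\delta_s(\Lambda)/\sqrt2$ in type III. Lemma \ref{lower} says that $(v,\lambda)\ge\beta$ for every exponent in (\ref{series}). For $\im u\to\infty$ we obtain
$$|\Psi(\omega_{z(u)})|\le e^{-2\pi\beta\im(u-u_0)}\sum_v\big|b(v)e^{2\pi i(v,z_1(q))}\big|=O(|q|^\beta).$$
Thus $\psi$ extends over $s$, with $\ord_s\psi\ge\beta$. Since $\sum_{s\in S}\ord_s\psi\le k\deg\sL$ and $\delta_s(\Lambda)\ge\delta_s$, the proposition follows.
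\end{proof}

\section{A rigid Calabi--Yau 3-fold with five singular fibres}

\begin{lemma}\label{h21}
Let $f:X\to\P^1$ be a Calabi--Yau $3$-fold fibred by semi-stable $K3$ surfaces. Then
$$h^{2,1}(X)=\rho-23+\#\{s\text{ of type III}\}+\sum_{s\text{ of type II}}\delta_s .$$
\end{lemma}

\begin{proof}
All fibres are Kulikov fibres. One of type II has $\delta_s+1$ components, and one of type III with $t_s$ triple points has $t_s/2+2$. The monodromy group acts on the generic N\'eron--Severi group through a finite quotient. It is generated by unipotent elements, so this action is trivial. Hence
$$h^{1,1}(X)=1+\rho+\sum_{II}\delta_s+\sum_{III}(t_s/2+1).$$
The smooth locus of a semi-stable fibre has the Euler number $24$ of the general fibre. The singular locus has Euler number $0$ in type II and $t_s$ in type III. So $2(h^{1,1}-h^{2,1})=48+\sum_{III}t_s$.
\end{proof}

The next example is a Kummer quotient of one of Schoen's fibre products \cite{Sn}. Such quotients were studied in \cite{KK}, and we claim no novelty for the construction.

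\begin{proposition}
There is a rigid projective Calabi--Yau $3$-fold fibred by semi-stable $K3$ surfaces, with five singular fibres and $\rho=18$.
\end{proposition}

\begin{proof}
Let $E$ and $E'$ be the rational elliptic surfaces over the $z$-line given by
$$y^2=x(x-1)(x-z^2),\qquad y^2=x(x-1)\big(x-(1-z)^2\big).$$
They are semi-stable. Over $z=\infty,0,1,-1,2$ the pairs $(n_s,n'_s)$ are
$$(4,4),\quad(4,2),\quad(2,4),\quad(2,0),\quad(0,2).$$
The fibre over $-1$ shows that the geometric generic fibres are not isogenous.

The product $E\times_{\P^1}E'$ has trivial dualizing sheaf. Its singularities are nodes $x_1x_2=x_3x_4$ over $\infty,0,1$. Number the components $\Theta_i$, $\Theta'_j$ of these fibres cyclically, starting with $0$ at the zero section. Each node lies on exactly one of the disjoint surfaces $\Theta_i\times\Theta'_j$ with $i,j$ even. Blowing up these surfaces gives a projective small resolution $Y$. It is semi-stable over $\P^1$, and the inversion $\iota$ lifts to it.

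Since all $n_s,n'_s$ are even, the inversion fixes no node of a fibre of $E$ or $E'$. So the fixed locus of $\iota$ consists of the sixteen disjoint $2$-torsion sections, along which $Y\to\P^1$ is smooth. A component of a fibre is either $\iota$-invariant or disjoint from its image. Blow up the sixteen sections and divide by $\iota$. The result $X$ is smooth and projective, has trivial canonical bundle, and is semi-stable over $\P^1$. Its very general fibre is a Kummer surface with $\rho=18$, and $H^1(X,\sO_X)=H^1(\P^1,\sO_{\P^1})=0$.

The fibres over $\infty,0,1$ are of type III. Those over $-1$ and $2$ are of type II with two components. Lemma \ref{h21} gives $h^{2,1}(X)=18-23+3+2=0$.
\end{proof}

\section{Proof of the theorems and the corollary}

{\bf Proof of Theorem \ref{A}}:\quad Choose a finite cover $\sigma:C'\to C$ such that a smooth model $f':X'\to C'$ of the pulled back family is unipotent. There is an inclusion $f'_*\omega_{X'/C'}\subset\sigma^*f_*\omega_{X/C}$ \cite[Section 3]{V}, while $\sum\delta_s$ is multiplied by $\deg\sigma$. So we may assume that $f$ is unipotent.

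If $S=\emptyset$, then (\ref{main}) is the semi-positivity of the Hodge bundle. Let $S\ne\emptyset$. If $T$ is not split, Propositions \ref{good} and \ref{order} give
$$\frac k{12}\sum_{s\in S}\delta_s<k\deg\sL,$$
so (\ref{main}) holds and is strict. If $T$ is split, Proposition \ref{split} gives both (\ref{main}) and the assertions on equality. Finally, the Kulikov fibres have at most $\frac12\sum\delta_s^2\le\frac12(\sum\delta_s)^2\le72(\deg f_*\omega_{X/C})^2$ triple points.\\

{\bf Proof of Theorem \ref{B}}:\quad The inequalities follow from (\ref{main}) and the two forms of (\ref{ar}). Put $d=\deg\Omega^1_C(\log S)>0$. If equality holds in a) or b), then it holds in (\ref{main}). So $T$ is split, and conditions (a) and (b) of Proposition \ref{split} are satisfied. We use the notation of Section 2. The base change made there affects neither $T$ nor the universal cover of $C\setminus S$.

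Hurwitz's formula for $C\to X(3)$ gives $\deg g_*\omega_{E/C}\le d/2$. Equality holds exactly when $C\setminus S\to Y(3)$ is a finite \'etale cover, that is, when $\tau$ maps the universal cover isomorphically onto $\sH$. In that case every primitive $x\in H$ is a vanishing cycle of $g$ along some path to $S$. The same statements hold for $g'$.

a) Equality gives $\deg g_*\omega_{E/C}+\deg g'_*\omega_{E'/C}=d$, so $\tau$ and $\tau'$ are both isomorphisms. Hence $\tau'=\gamma\tau$ for some $\gamma\in PSL_2(\R)$, which conjugates one subgroup of finite index of $PSL_2(\Z)$ into another. Such a $\gamma$ is represented by a primitive integral matrix of some determinant $\ell>0$. Changing the symplectic bases, we may assume that $\tau'=\ell\tau$. At the point $s$ below the cusp $i\infty$ we have $n'_s=\ell n_s>0$, and (b) forces $\ell=1$.

Thus $\tau'=\tau$. Identifying $H'$ with $H$, we see that $T_\Q$ is the space of symmetric tensors. By (a), the lattice $T$ contains $x\otimes x$ for every primitive $x\in H$. So it is the whole lattice of symmetric tensors, with basis
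$$a\otimes a,\qquad b\otimes b,\qquad a\otimes b+b\otimes a .$$
This lattice is $U\oplus\langle2\rangle$.

Conversely, if $T\cong U\oplus\langle2\rangle$, embed it in this way. The embedding is primitive and $\tau=\tau'$, so (a) and (b) hold. If moreover $\tau$ is an isomorphism, then $\deg\sL=d$, and equality follows.

b) The iterated Kodaira--Spencer map is a non-zero multiple of $d\tau\,d\tau'$. So we may assume that $\tau'$ is constant, and then $\deg\sL=\deg g_*\omega_{E/C}$. Equality implies that $\tau$ is an isomorphism. By (a), the lattice $T$ contains $x\otimes H'$ for every primitive $x\in H$, whence $T=U^2$. The converse follows from Proposition \ref{split} as before.

In both cases the monodromy acts on the variable $\tau$ through $PSL_2(\Z)$. So $C\setminus S$ is the quotient of $\sH$ by a subgroup of $PSL_2(\Z)$, and the index is finite because the area is finite.

\begin{remark}\label{inose}
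Let $A=E_4(\tau)$, $B=E_6(\tau)$, $A'=E_4(\tau')$, $B'=E_6(\tau')$ be the normalized Eisenstein series. Inose's surface
$$y^2=x^3-3AA'\xi^4x+\xi^5\big((A^3-B^2)\xi^2-2BB'\xi+(A'^3-B'^2)\big)$$
is a $K3$ surface with rational double points, and its transcendental lattice is Hodge isometric to that of $E_\tau\times E_{\tau'}$ (see \cite{Sh}). Take $\tau'=\tau$, or $\tau'$ constant. This gives a family over $Y(3)$.

Around a point of $Y(3)$ the monodromy of $\T$ is $\pm1$, since it fixes the period map. It is $+1$, since rational double points can be resolved simultaneously after a base change, so that the relative $2$-form has a non-zero limit period. A further finite \'etale cover of $Y(3)$ makes the monodromy unipotent at the cusps. Smooth projective models of these two families reach the bounds of Theorem \ref{B}.
\end{remark}

{\bf Proof of Corollary \ref{Cor}}:\quad i) Let $P$ and $Q$ be the sums of $\delta_s$ over the Kulikov fibres of type III and of type II. The Picard number of $X$ is at most
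$$1+\rho+Q+\sum_{III}\Big(\frac{\delta_s^2}4+1\Big).$$
If $P=Q=0$, this is at most $21$. Otherwise $\rho\le19$. If $P>0$, then $\delta_s\ge2$ for each type III fibre, and so
$$Q+\sum_{III}\Big(\frac{\delta_s^2}4+1\Big)\le Q+\frac{P^2}4+1\le\frac{(P+Q)^2}4+1 .$$
The resulting bound also holds for $P=0$, because $Q\le Q^2/4+1$. Now use $P+Q\le12\deg f_*\omega_{X/C}$.

ii) Here $\omega_{X/\P^1}=f^*\sO(1)$, so $\delta_s\le12$. A type III fibre has $t\le72$ triple points and $t/2+2\le38$ components. A type II fibre has at most $13$ components.

To attain the bounds we use the compactification procedure of \cite{Pz}. The anticanonical polytope of $\P(1,1,1,3)$ is reflexive, of normalized volume $6^3/3=72$. The fan over a regular unimodular triangulation of its boundary defines a smooth projective toric $3$-fold $Z$ with $|-K_Z|$ free. The toric boundary of $Z$ has $72$ triple points. Take the pencil spanned by this boundary and a general $K3$ surface in $|-K_Z|$, and blow up its base curves one after another. The fibres of the resulting fibration are anticanonical, and the strict transform of the boundary is a Kulikov fibre with the same dual complex.

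iii) Here $C=\P^1$, $\deg f_*\omega_{X/\P^1}=2$, and all fibres are Kulikov fibres. Each singular fibre has $\delta_s\ge1$, and Theorem \ref{A} gives both bounds.

\end{document}
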